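\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[sub-Laplacians, two-term Weyl asymptotics]{Dirichlet sub-Laplacians on Carnot groups: two-term Weyl asymptotics and sharp remainders}
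\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large eigenvalues of the Dirichlet sub-Laplacian on a bounded open subset of a Carnot group. For a class of groups containing all groups of step two and all non-abelian free Carnot groups, we prove Weyl's two-term law on every Lipschitz domain, with no hypothesis on periodic trajectories or characteristic points. On an arbitrary Carnot group we prove the two-term law for Riesz means of every positive order, and the optimal remainder estimate for the counting function of a $C^2$ domain. Applications concern P\'olya's inequality and the spectral determination of the horizontal perimeter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the distribution of the eigenvalues of the Dirichlet sub-Laplacian $-\mathcal L_\Omega$ on a bounded open subset $\Omega$ of a Carnot group $\G$ of homogeneous dimension $Q$. The main theorem of Carfagnini and Gordina \cite{CG} says that the semigroup of this operator is Hilbert--Schmidt and that its spectrum is a sequence $0<\lambda_1\le\lambda_2\le\cdots\to\infty$. We sharpen this by finding the first two terms in the asymptotics of $\lambda_n$ and of the Hilbert--Schmidt norm. The usual construction of a parametrix for the wave equation is not available here, because the operator is not elliptic and the boundary may be rough or have characteristic points.

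Our results are collected in Theorem~\ref{t.main}. The principal one is the formula
\begin{equation}\label{e.weyl}
\#\{n:\lambda_n<\lambda\}=c_\G|\Omega|\lambda^{\frac Q2}-\B(\Omega)\lambda^{\frac{Q-1}2}+o\big(\lambda^{\frac{Q-1}2}\big),
\end{equation}
where $\B(\Omega)>0$ is an anisotropic horizontal perimeter. We prove it for every bounded Lipschitz domain in the groups that we call admissible. These include all groups of step two, all non-abelian free Carnot groups and the model filiform groups, each with any inner product. On every Carnot group we prove \eqref{e.weyl} in the sense of Riesz means of any positive order, and we prove the one-term law with the optimal remainder $O(\lambda^{(Q-1)/2})$ when $\partial\Omega$ is $C^2$. We have not been able to decide whether \eqref{e.weyl} itself holds on every non-abelian Carnot group.

In $\R^d$ formula \eqref{e.weyl} is Weyl's conjecture. Seeley \cite{Seeley} obtained the sharp remainder for smooth domains, and Ivrii \cite{Ivrii80} obtained the second term when the periodic billiard trajectories have measure zero. Without this hypothesis the conjecture is open even for smooth domains, see \cite[Section 7.4]{Krejcirik}. For Euclidean Lipschitz domains the second term is known for the heat trace by Brown \cite{Brown}, and for Riesz means of positive order by Frank and Larson \cite{FL}. Like \cite{FL}, we integrate a pointwise estimate whose error decays with the distance to the boundary.

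For sub-Laplacians the leading term goes back to M\'etivier \cite{Metivier}, see also \cite{ChenChen}. On the Heisenberg group, upper bounds for Riesz means with the sharp leading constant were proved in \cite{HL} and improved by negative lower order terms in \cite{KRW,KRW2}. The results of \cite{CG} have been extended to Dirichlet metric measure spaces in \cite{CGT} and to subordinated operators in \cite{GLPS}. We know of no earlier result giving the second term, or the sharp remainder, for general domains in a non-abelian Carnot group. The closest work concerns magnetic Schr\"odinger operators, see \cite{CFFH,Ivrii10}. In particular, Cornean, Fournais, Frank and Helffer \cite{CFFH} observed that in a strong magnetic field on a planar $C^2$ domain no dynamical hypothesis is needed at energies between Landau levels. In our setting the spectrum on the whole group has no gaps, and in groups such as the product of the Heisenberg group with $\R$ waves do cross the domain at a speed of order one.

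The proof has two ingredients. First, we replace the boundary by a potential wall and average over a small perturbation of the wall. This bounds the time that a wave of given energy spends near the boundary. The device is borrowed from the theory of random operators \cite{Wegner,CH}. Second, we show that a wave with a non-zero central frequency drifts along the center in a fixed direction, however it is reflected, and so does not return to its starting point. This is a positive commutator argument in the spirit of Mourre \cite{Mourre}, and it has no analogue in $\R^d$.

Section~\ref{s.prelim} introduces admissible groups and the constants in \eqref{e.weyl}. In Section~\ref{s.main} we state the main theorem and reduce it to two resolvent estimates, which are proved in Section~\ref{s.comm}. Section~\ref{s.appl} contains applications.

\section{Preliminaries}\label{s.prelim}

\subsection{Carnot groups}
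Throughout, $\G$ is a Carnot group of step $r\ge2$ with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_r$, identity $e$, dilations $\delta_t$, and $Q=\sum k\dim V_k$. We use exponential coordinates, and write $x_1\in V_1$ for the first component of $x\in\G$. Elements of $\mathfrak g$ act as left-invariant vector fields.

An inner product on $V_1$ is fixed. We extend it to $\mathfrak g$ by making the layers orthogonal and giving $V_k$ the quotient inner product under the iterated bracket $V_1^{\otimes k}\to V_k$. This defines a left-invariant Riemannian metric with distance $d_0$. Its volume $dx$ is a bi-invariant Haar measure, and is Lebesgue measure in our coordinates. The Carnot--Carath\'eodory distance $d$, with balls $B(x,\ell)$, satisfies $d_0\le d\le C(1+d_0)$.

For $\tau\in V_r^*$ consider the bilinear form $J_\tau(X,Y)=\tau([X,Y])$ on $V_1\times V_{r-1}$ and its left kernel
\[
\K_\tau=\{X\in V_1:\tau([X,V_{r-1}])=0\}.
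\]
We call $\tau$ \emph{regular} if $J_\tau$ has the largest rank occurring in this family.

\begin{definition}\label{d.adm}
The group $\G$ is \emph{admissible} if for every regular $\tau$ the Lie algebra $\mathfrak g/\ker\tau$ has a derivation $\theta$ which preserves $V_1$ and whose restriction to $V_1$ is symmetric, non-negative, non-zero, and vanishes on $\K_\tau$.
\end{definition}

\begin{example}\label{ex.adm}
The following groups are admissible for every inner product on $V_1$.

(1) \emph{Groups of step two.} Let $\theta$ be the orthogonal projection onto $\K_\tau^\perp$ on $V_1$, and multiplication by $2$ on $V_2/\ker\tau$.

(2) \emph{Groups with $\K_\tau=0$ for some $\tau$.} Let $\theta$ be the generator of the dilations.

(3) \emph{Model filiform groups}, given by $[X_1,X_j]=X_{j+1}$ for $2\le j\le r$, with $r\ge3$. Here $\K_\tau=\R X_2$. Adding a multiple of $X_2$ to $X_1$ we may assume $X_1\perp X_2$. Put $\theta X_1=X_1$ and $\theta X_j=(j-2)X_j$ for $j\ge2$. The case $r=3$ is the Engel group.

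(4) \emph{Free Carnot groups} with $m\ge2$ generators and step $r\ge3$. If $(m,r)=(2,3)$, then $\mathfrak g/\ker\tau$ is the Engel algebra and (3) applies. Otherwise $\dim V_{r-1}\ge m$, and $\operatorname{ad}X$ is injective on $V_{r-1}$ for $0\ne X\in V_1$. Thus $\{\tau:\K_\tau\ne0\}$ is the union of an $(m-1)$-parameter family of subspaces of codimension at least $m$, and (2) applies.
\end{example}

\subsection{Sub-Laplacians and local spectral measures}
Let $\{X_j\}$ be an orthonormal basis of $V_1$, let $\nabla=(X_j)$ and $\mathcal L=\sum X_j^2$, and put $L=-\mathcal L$. The operator $L_\Omega=-\mathcal L_\Omega$ is associated with the closure of the form $\|\nabla f\|^2$ on $C_c^\infty(\Omega)$. Unmarked norms are $L^2$ norms, and inner products are linear in the second argument. We write $N(E,H)$ for the number of eigenvalues of $H$ strictly below $E$.

We use the following facts from \cite{Folland,Hormander,VSC}. The kernel $p_t(x,y)$ of $e^{-tL}$ is positive, left-invariant and Schwartz in each variable, and
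\[
p_{a^2t}(\delta_ax,\delta_ay)=a^{-Q}p_t(x,y),\qquad p_t(x,y)\le Ct^{-Q/2}e^{-d(x,y)^2/Ct}.
\]
If $U$ is bounded together with its left-invariant derivatives and $(L+U)u=f$, then for each left-invariant differential operator $P$ there are finitely many such operators $P_i$ with
\begin{equation}\label{e.subell}
\|Pu\|_{L^2(B(x,1))}\le C\|u\|_{L^2(B(x,2))}+C\sum\|P_if\|_{L^2(B(x,2))},\qquad x\in\G.
\end{equation}

Let $g_u$ be the hypoelliptic Brownian motion with generator $\mathcal L$ started at $e$, and let $B_u$ be its component in $V_1$. We denote by $\Prob_t,\E_t$ the law and expectation conditioned on $g_t=e$. If $H=L+U$ with $U\ge-1$ smooth and bounded, then $0\le e^{-tH}(x,y)\le e^tp_t(x,y)$. The \emph{local spectral measure} $\Pi_y$ of $H$ is the measure on $[-1,\infty)$ such that $e^{-\lambda}\Pi_y(d\lambda)$ is the spectral measure of the vector $e^{-H/2}(\cdot,y)$. By the Feynman--Kac formula
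\begin{equation}\label{e.FK}
\int e^{-t\lambda}\Pi_y(d\lambda)=e^{-tH}(y,y)=p_t(e,e)\,\E_t\exp\Big(-\int_0^tU(yg_u)\,du\Big).
\end{equation}
We write $\Pi_y(f)=\int f\,d\Pi_y$, so that $\Tr Wf(H)=\int W(y)\Pi_y(f)\,dy$ for $W,f\ge0$. For $U=0$ the local spectral measure is
\[
\Pi^0=c_\G\,d\big(\lambda_+^{Q/2}\big),\qquad c_\G=\frac{p_1(e,e)}{\Gamma(1+Q/2)}.
\]

\subsection{The boundary term: a probabilistic description}
Let $\Omega$ be a non-empty bounded open set with Lipschitz boundary in the Euclidean sense. Let $\sigma$ be the Riemannian surface measure on $\partial\Omega$, let $n$ be the outer unit normal, and let $n_H$ be its component in $V_1$. The horizontal perimeter of $\Omega$ is $\int|n_H|\,d\sigma$, and the characteristic points are the zeros of $n_H$.

\begin{definition}
For $\xi\in V_1$ we set
\[
\beta(\xi)=\frac{p_1(e,e)}{\Gamma\big(\frac{Q+1}2\big)}\,\E_1\max_{0\le u\le1}\langle\xi,B_u\rangle,\qquad\text{and}\qquad \B(\Omega)=\int_{\partial\Omega}\beta(n_H)\,d\sigma.
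\]
\end{definition}

On $[0,1/2]$ the law $\Prob_1$ has a positive bounded density with respect to the unconditioned law, and $\Prob_1$ is invariant under time reversal. Hence $0<\beta(\xi)\le C|\xi|$ for $\xi\ne0$. The divergence theorem gives $\int\langle x_1,n_H\rangle\,d\sigma=|\Omega|\dim V_1$, and therefore $0<\B(\Omega)<\infty$.

\section{Spectral asymptotics of the sub-Laplacian on a set $\Omega$}\label{s.main}

\begin{theorem}\label{t.main}
Let $\Omega$ be a non-empty bounded open set with Lipschitz boundary in a Carnot group $\G$ of step $r\ge2$. The following hold as $\lambda\to\infty$.
\begin{enumerate}
\item If $\G$ is admissible, in particular if $r=2$, then
\[
N(\lambda,L_\Omega)=c_\G|\Omega|\lambda^{\frac Q2}-\B(\Omega)\lambda^{\frac{Q-1}2}+o\big(\lambda^{\frac{Q-1}2}\big).
\]
\item For every $\G$ and every $\gamma>0$,
\[
\sum_n(\lambda-\lambda_n)_+^\gamma=\int_0^\lambda(\lambda-t)^\gamma\,d\Big(c_\G|\Omega|t^{\frac Q2}-\B(\Omega)t^{\frac{Q-1}2}\Big)+o\big(\lambda^{\gamma+\frac{Q-1}2}\big).
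\]
\item For every $\G$, if $\partial\Omega$ is $C^2$, then
\[
N(\lambda,L_\Omega)=c_\G|\Omega|\lambda^{\frac Q2}+O\big(\lambda^{\frac{Q-1}2}\big),
\]
and there is no such $\Omega$ for which $O$ can be replaced by $o$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.eig}
Put $\bar\lambda_n=\big(n/(c_\G|\Omega|)\big)^{2/Q}$. In case (1),
\[
\lambda_n=\bar\lambda_n+\frac{2\B(\Omega)}{Q\,c_\G|\Omega|}\,\bar\lambda_n^{1/2}+o\big(n^{1/Q}\big).
\]
In case (3), $\lambda_n=\bar\lambda_n+O(n^{1/Q})$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{c.eig}]
Insert the asymptotics in $N(\lambda_n,L_\Omega)<n\le N(\lambda_n+1,L_\Omega)$ and solve for $\lambda_n$.
\end{proof}

\subsection{Replacing the boundary by a potential}
For $R\ge2$ put $\Omega_R=\delta_R\Omega$ and $M=R^{Q-1}$. The operator $L_{\Omega_R}$ is unitarily equivalent to $R^{-2}L_\Omega$, so we may work at bounded energy and let $R\to\infty$.

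Let $\phi$ be the signed $d_0$-distance to $\partial\Omega$, positive in $\Omega$, and let $\rho(x)=R\phi(\delta_{1/R}x)$. Then $|Y\rho|\le R^{1-k}|Y|$ for $Y\in V_k$, and $\rho$ is $1$-Lipschitz for $d$. Since $\partial\Omega$ is Lipschitz and compact,
\begin{equation}\label{e.vol}
|\{0<\rho<t\}|\le CMt,\qquad |\{|\rho|<t\}|\le CMt^Q,\qquad t\ge1.
\end{equation}

Fix $0<\eps\le1/4$. Let $j_\eps$ be a smooth probability density supported in $B(e,\eps)$ and invariant under inversion, and put $\tilde\rho(x)=\int\rho(xg)j_\eps(g)\,dg$. Then $|\tilde\rho-\rho|\le\eps$. Let $\Lambda=6+3\eps^{-2}$. Choose a smooth non-increasing function $\Upsilon_+$ equal to $\Lambda$ on $(-\infty,-2\eps]$ and to $0$ on $[-\eps,\infty)$, and let $\Upsilon_-=\Upsilon_+(\cdot-5\eps)$. For $|s|\le1$ define
\[
W=e^{-\sqrt{1+\tilde\rho^2}},\qquad U=\Upsilon_\pm(\tilde\rho)+sW,\qquad H_s^\pm=L+U .
\]
The left-invariant derivatives of $\tilde\rho$ of positive order are bounded uniformly in $R$, and $Y\tilde\rho(x)=\int((\operatorname{Ad}_{g^{-1}}Y)\rho)(xg)j_\eps(g)\,dg$. Hence \eqref{e.subell} holds uniformly in $R$ and $s$, and
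\begin{equation}\label{e.slow}
|YU|+|YW|\le CR^{1-k}|Y|\,W,\qquad Y\in V_k.
\end{equation}
Since $U\to\Lambda$ at infinity, the spectrum of $H_s^\pm$ below $\Lambda$ is discrete.

\begin{lemma}\label{l.sandwich}
If $E\le2$ and $0\le s\le1$, then $N(E,H^-_s)\le N(E,L_{\Omega_R})\le N(E,H^+_{-s})$.
\end{lemma}

\begin{proof}
The second inequality holds because the potential of $H^+_{-s}$ is non-positive on $\Omega_R$. For the first, take Lipschitz functions $\chi_1,\chi_2$ of $\rho$ with $\chi_1^2+\chi_2^2=1$, with $\chi_1=0$ for $\rho\le\eps$ and $\chi_2=0$ for $\rho\ge2\eps$, and with $|\nabla\chi_1|^2+|\nabla\chi_2|^2\le3\eps^{-2}$. The form of $H^-_s-E$ at $f$ equals
\[
\|\nabla(\chi_1f)\|^2-E\|\chi_1f\|^2+\|\nabla(\chi_2f)\|^2+\int\big(U-E\chi_2^2-|\nabla\chi_1|^2-|\nabla\chi_2|^2\big)|f|^2 .
\]
The last integral is non-negative, since $U\ge0$ everywhere and $U\ge\Lambda$ on $\{\rho\le2\eps\}$. The claim follows from the min-max principle.
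\end{proof}

\begin{notation}
From now on $H=H_s$ is either of $H_s^\pm$, and $\Pi_y$ is its local spectral measure. Unless stated otherwise, $z=E+i/T$ with $E\in[1/2,2]$ and $T\ge1$. We put
\[
\psi_y=p_{1/2}(\cdot,y),\qquad u_y=(H-z)^{-1}\psi_y,\qquad F_y(z)=\langle\psi_y,u_y\rangle=\int\frac{\mu_y(d\lambda)}{\lambda-z},
\]
where $\mu_y$ is the spectral measure of $\psi_y$. Since $H$ and $\psi_y$ are real, $F_y'(z)=\int u_y^2$. The same objects for $L$ are $u_y^0$, $F^0$ and $e^{-\lambda}\Pi^0$. This last measure has a smooth density on $(0,\infty)$, so $F^0$ and its derivative are bounded for the above $z$. For a fixed $\gamma\ge0$ we write $f_E(\lambda)=(E-\lambda)^\gamma\one_{\lambda<E}$.

Constants may depend on $\G,\Omega,\eps,\gamma$ and on auxiliary exponents, but not on $R,s,y,E,T$ or on the length $\ell$ used below. The symbol $O(\ell^{-\infty})$ means $O(\ell^{-k})$ for every $k$.
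\end{notation}

\subsection{Locality, a Tauberian lemma, and spectral averaging}

\begin{lemma}\label{l.local}
Let $0<\alpha<1$ and $|\rho(y)|\ge2\ell\ge4$. Put $\Lambda_y=0$ if $y\in\Omega_R$, and $\Lambda_y=\Lambda$ otherwise. The following hold with constants independent of $\eps$.
\begin{enumerate}
\item Suppose that $\|\varphi\|\le C$ and $\varphi$ has norm $O(\ell^{-\infty})$ outside $B(y,\ell/4)$. If $|\zeta|\le5$ and $\dist(\zeta,[-1,\infty))\ge\ell^{\alpha-1}$, then
$\|(H-\zeta)^{-1}\varphi-(L+\Lambda_y-\zeta)^{-1}\varphi\|=O(\ell^{-\infty})$.
\item The measure $e^{-\lambda}\Pi_y-e^{-\Lambda_y}\mu_y$ has total variation $O(\ell^{-\infty})$.
\item If $f$ is a fixed smooth function vanishing on $[3,\infty)$, then $\Pi_y(f)=\one_{\Omega_R}(y)\Pi^0(f)+O(\ell^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B(y,\ell)$ we have $|U-\Lambda_y|\le e^{1-\ell}$.

(1) We may assume that $\varphi$ is supported in $B(y,\ell/4)$, and we argue as in \cite{CT}. Conjugation by $\exp(a\ell^{\alpha-1}\min(d(y,\cdot),\ell))$ changes $L$ by a form bounded by $Ca\ell^{\alpha-1}(L+1)$. For a small constant $a$ this at most doubles the norm of $(L+\Lambda_y-\zeta)^{-1}$ as a map from the dual of the form domain to the form domain, which is $O(\ell^{1-\alpha})$. Hence $u=(L+\Lambda_y-\zeta)^{-1}\varphi$ and $\nabla u$ have norm $O(\ell^{-\infty})$ outside $B(y,\ell/2)$. Let $\chi$ be a cutoff supported in $B(y,\ell)$ and equal to $1$ on $B(y,\ell/2)$. Then $(H-\zeta)\chi u=\varphi+O(\ell^{-\infty})$, and we apply $(H-\zeta)^{-1}$.

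(2) The Brownian motion leaves $B(e,\ell)$ before time $1/2$ with probability $O(\ell^{-\infty})$. By the Feynman--Kac formula, the bounded function $e^{-H/2}(\cdot,y)-e^{-\Lambda_y/2}\psi_y$ is therefore $O(\ell^{-\infty})$ in $L^1$, and hence in $L^2$.

(3) Cut $f$ off below $-1$. Then $\int e^\lambda f\,d\mu_y$ is the integral of $F_y$ against a multiple of $\bar\partial\tilde f$, where $\tilde f$ is an almost analytic extension of $e^\lambda f$ supported in $|\zeta|\le5$. The region $|\operatorname{Im}\zeta|\le\ell^{-1/2}$ contributes $O(\ell^{-\infty})$. Elsewhere we use (1), and we conclude by (2).
\end{proof}

The same conjugation applied to $H$, together with \eqref{e.subell}, shows that $u_y$ is a Schwartz function. Now let $\rho(y)\ge2\ell\ge4$, $T_0=\ell^{1-\alpha}$ and $z_0=E+i/T_0$. Part (1) gives $\|(H-z_0)^{-1}\psi_y\|^2\le CT_0$. For $T\ge T_0$ we have $|\lambda-z|^{-1}\le(T/T_0)|\lambda-z_0|^{-1}$, and so
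\begin{equation}\label{e.unorm}
\|u_y\|\le CT\ell^{-(1-\alpha)/2},\qquad T\ge\ell^{1-\alpha}.
\end{equation}

The next lemma is a variant of Pleijel's formula \cite{Pleijel}.

\begin{lemma}\label{l.pleijel}
Let $\mu$ be a finite positive measure on $[-1,\infty)$ and $F(\zeta)=\int(\lambda-\zeta)^{-1}d\mu$. Let $\Gamma_T$ be the polygonal path through $z,\ E+i,\ -2+i,\ -2-i,\ E-i,\ \bar z$. Then
\[
\Big|\int e^\lambda f_E\,d\mu+\frac1{2\pi i}\int_{\Gamma_T}e^\zeta(E-\zeta)^\gamma F(\zeta)\,d\zeta\Big|\le CT^{-1-\gamma}|F(z)|.
\]
\end{lemma}

\begin{proof}
If $\mu$ is the unit mass at $\lambda\ne E$, then by Cauchy's formula the expression inside the absolute value is
\[
\frac1{2\pi}\int_{-1/T}^{1/T}\frac{e^{E+it}(-it)^\gamma}{E+it-\lambda}\,dt=\frac{k_T}{z-\lambda}+O\Big(\frac{T^{-2-\gamma}}{|\lambda-z|^2}\Big),
\]
where $k_T=\frac1{2\pi}\int_{-1/T}^{1/T}e^{E+it}(-it)^\gamma dt=O(T^{-1-\gamma})$. For $|\lambda-E|\ge1/T$ this follows by replacing the denominator by $z-\lambda$. For $|\lambda-E|\le1/T$ it says that the integral is $O(T^{-\gamma})$. This is clear if $\gamma>0$, and follows from $|\int_{-1/T}^{1/T}(x+it)^{-1}dt|\le\pi$ if $\gamma=0$. The bound extends to $\lambda=E$ by continuity from the right. Now integrate against $\mu$ and use $\int|\lambda-z|^{-2}d\mu=T\operatorname{Im}F(z)$.
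\end{proof}

\begin{lemma}\label{l.average}
For every $x\in\G$,
\begin{equation}\label{e.dwell1}
\int_\G\Big(1+\frac{d(x,y)^2}{T^2}\Big)|u_y(x)|^2dy\le C+C\int_{\lambda\le3}\frac{\Pi_x(d\lambda)}{|\lambda-z|^2}.
\end{equation}
For $\varsigma\in\{1/2,1\}$,
\begin{equation}\label{e.dwell2}
\int_{-1}^1\int_\G\|W^{\varsigma/2}u_y\|^2\,dy\,ds\le CMT^{2-\varsigma}\log^Q(2T).
\end{equation}
\end{lemma}

\begin{proof}
The function $u_y(x)$ is the kernel of $(H-z)^{-1}e^{-L/2}$, and
\[
(H-z)^{-1}=\int_0^{1/2}e^{t(z-H)}dt+e^{z/2}e^{-H/2}(H-z)^{-1}.
\]
The first term contributes a kernel with a Gaussian bound. The second contributes $e^{z/2}(e^{-L/2}\varphi)(y)$, where $\varphi=(H-z)^{-1}e^{-H/2}(\cdot,x)$. The quantity $\|\varphi\|^2=\int|\lambda-z|^{-2}e^{-\lambda}d\Pi_x$ is bounded by the right side of \eqref{e.dwell1}, and $\|\nabla\varphi\|\le C(1+\|\varphi\|)$. Pair the equation for $\varphi$ with $\chi^2\varphi$, where $\chi=\min(d(x,\cdot),k)$, and take imaginary parts. This gives $T^{-1}\|\chi\varphi\|\le C+2\|\nabla\varphi\|$. Letting $k\to\infty$ and using the Gaussian bound for $e^{-L/2}$ we obtain \eqref{e.dwell1}.

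Next we recall the spectral averaging inequality, see \cite{CH}. For a bounded interval $I$ and $f\in L^2$,
\begin{equation}\label{e.specav}
\int_\R\|\one_I(H_0+sW)W^{1/2}f\|^2ds\le2\pi|I|\,\|f\|^2 .
\end{equation}
Indeed, let $\operatorname{Re}\zeta\in I$ and $\operatorname{Im}\zeta=|I|$. The function $s\mapsto\langle W^{1/2}f,(H_0+sW-\zeta)^{-1}W^{1/2}f\rangle$ is holomorphic for $\operatorname{Im}s\le0$, has non-negative imaginary part, and is bounded by $\|f\|^2/|\operatorname{Im}s|$. By the Herglotz representation the integral of its imaginary part over $\R$ is at most $\pi\|f\|^2$, which gives \eqref{e.specav}.

Let $\varphi$ now be an eigenfunction of $H$ with eigenvalue at most $3$. Pairing its equation with $W^\varsigma\varphi$ and using $|\nabla W|\le CW$ we get $\int W^\varsigma|\nabla\varphi|^2\le C\int W^\varsigma|\varphi|^2$. Put $j^y(x)=j_a(y^{-1}x)$ with $a\le1$. Integration along horizontal curves of length at most $a$ gives
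\[
\int W^\varsigma(y)|\varphi(y)-\langle j^y,\varphi\rangle|^2dy\le Ca^2\int W^\varsigma|\nabla\varphi|^2 .
\]
So for a small fixed $a$ we have $\int W^\varsigma|\varphi|^2\le C\int W^\varsigma(y)|\langle j^y,\varphi\rangle|^2dy$. Sum over the eigenvalues in $I\subset[-1,3]$, and apply \eqref{e.specav} to $f=W^{-1/2}j^y$. Together with \eqref{e.vol} this yields
\[
\int_{-1}^1\Tr W^\varsigma\one_I(H_s)\,ds\le C\int W^\varsigma\min\Big(1,\frac{|I|}W\Big)dy\le CM|I|^\varsigma\log^Q\Big(2+\frac1{|I|}\Big).
\]
Finally, integrate \eqref{e.dwell1} against $W^\varsigma(x)\,dx\,ds$ and decompose dyadically in $|\lambda-E|$ to obtain \eqref{e.dwell2}.
\end{proof}

\subsection{The two-term law}
For $T$ comparable to $\ell$, the bound $|F_y'|\le\|u_y\|^2$ and \eqref{e.unorm} give roughly $|F'_y|\le C\ell$. The next proposition gains a power of $\ell$. It is the only place where admissibility is used, and it is proved in Section~\ref{s.key}.

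\begin{proposition}\label{p.key}
Let $\G$ be admissible. There are $c_0,\alpha_0>0$, depending only on $\G$, such that if $0<\alpha\le\alpha_0$, $\rho(y)\ge2\ell\ge4$ and $\ell^{1-\alpha}\le T\le\ell^{1+\alpha}$, then
\[
|F_y'(z)|\le C\ell^{1-c_0}\big(1+\|W^{1/2}u_y\|^2\big).
\]
\end{proposition}

\begin{corollary}\label{c.tail}
Suppose that $\gamma>0$, or that $\gamma=0$ and $\G$ is admissible. Then there is $\alpha>0$ such that for $\ell\ge2$ and $E\in[1/2,2]$,
\[
\int_{-1}^1\int_{|\rho|\ge2\ell}\big|\Pi_y(f_E)-\one_{\Omega_R}(y)\Pi^0(f_E)\big|\,dy\,ds\le CM\ell^{-\alpha}.
\]
\end{corollary}

\begin{proof}
The set $\{\rho\le-2\ell\}$ is handled by \eqref{e.vol} and Lemma~\ref{l.local}(3), applied to a smooth majorant of $f_E$. By dyadic summation it remains to treat $\{2\ell\le\rho\le4\ell\}$, which has measure at most $CM\ell$. There we replace $\Pi_y$ by $e^\lambda\mu_y$, using Lemma~\ref{l.local}(2), and apply Lemma~\ref{l.pleijel} to $\mu_y$ and to $e^{-\lambda}\Pi^0$. Put $t_0=\ell^{-1+\alpha}$ and $t_1=\ell^{-1-\alpha}$. By Lemma~\ref{l.local}(1), $F_y-F^0=O(\ell^{-\infty})$ on $\Gamma_{1/t_0}$.

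If $\gamma>0$ we take $T=1/t_0$. Then the integrand is at most $Ct_0^{1+\gamma}\le C\ell^{-1-\alpha}$ for small $\alpha$.

If $\gamma=0$ we take $T=1/t_1$. For $t_1\le t\le t_0$ we bound $(F_y-F^0)(E+it)$ by integrating its derivative from $t_0$. The integrand is then at most
\[
Ct_1+Ct_0^2+Ct_0\int_{t_1}^{t_0}|F_y'(E+it)|\,dt .
\]
By Proposition~\ref{p.key} and \eqref{e.dwell2}, its integral over $y$ and $s$ is at most
\[
CM\ell(t_1+t_0^2)+Ct_0^2\,\ell^{1-c_0}M\ell^{1+2\alpha}\le CM\ell^{-\alpha},
\]
provided that $\alpha\le\min(\alpha_0,c_0/5,1/3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}, parts (1) and (2)]
Let $\gamma$ be as in Corollary~\ref{c.tail}. Put $I_+=[-\eps,0]$, $I_-=[0,\eps]$, and
\[
\Xi^\pm_{\eps,R}(f)=\frac1{\eps M}\int_{I_\pm}\big(\Tr f(H_s^\pm)-|\Omega_R|\,\Pi^0(f)\big)\,ds .
\]

\emph{The limit $R\to\infty$.} At $\sigma$-almost every $q\in\partial\Omega$ the boundary has a tangent plane, and then $\phi$ is differentiable at $q$ with gradient $-n(q)$. Work in a chart where $\Omega$ lies above a Lipschitz graph in a constant direction $\mathbf e$, and write
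\[
y=\delta_R\Big(q+\frac{a\,\mathbf e}{R\,|\langle\mathbf e,n(q)\rangle|}\Big),\qquad dy=M\,da\,d\sigma(q).
\]
For fixed $(q,a)$, both $\rho(yx)$ and $\tilde\rho(yx)$ converge to $a-\langle n_H(q),x_1\rangle$, locally uniformly in $x$. By \eqref{e.FK} and the continuity theorem for Laplace transforms, $\Pi_y$ converges vaguely to a measure $\Pi^{\eps,s}_{q,a}$. This is the local spectral measure at $e$ of the operator obtained from $H_s^\pm$ on replacing $\tilde\rho$ by $a-\langle n_H,x_1\rangle$.

By Fubini's theorem, for almost every $E$ the set of $(s,q,a)$ for which $E$ is an atom of $\Pi^{\eps,s}_{q,a}$ is null. Use bounded convergence and a partition of unity on $\{|\rho|<2\ell\}$, and Corollary~\ref{c.tail} on the complement. It follows that
\begin{equation}\label{e.limit}
\lim_{R\to\infty}\Xi^\pm_{\eps,R}(f)=\Xi_\eps^\pm(f):=\frac1\eps\int_{I_\pm}\int_{\partial\Omega}\int_\R\big(\Pi^{\eps,s}_{q,a}-\one_{a>0}\Pi^0\big)(f)\,da\,d\sigma\,ds
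\end{equation}
for $f=f_E$ and almost every $E\in[1/2,2]$, and that the integrals converge absolutely with a bound uniform in $E$.

Let $A_+$ and $A_-$ be the upper and lower limits of $M^{-1}(\Tr f_1(L_{\Omega_R})-|\Omega_R|\Pi^0(f_1))$. By scaling, replacing $f_1$ by $f_E$ multiplies them by $E^{\gamma+(Q-1)/2}$. Lemma~\ref{l.sandwich} and \eqref{e.limit} thus give
\[
\Xi^-_\eps(f_E)\le A_-E^{\gamma+\frac{Q-1}2}\le A_+E^{\gamma+\frac{Q-1}2}\le\Xi_\eps^+(f_E)\qquad\text{for a.e. }E\in[1/2,2].
\]
Fix $0\le k\in C_c^\infty(1/2,2)$ with $\int k(E)E^{\gamma+(Q-1)/2}dE=1$. The function $f=\int k(E)f_E\,dE$ is smooth and vanishes on $[2,\infty)$, and
\begin{equation}\label{e.squeeze}
\Xi_\eps^-(f)\le A_-\le A_+\le\Xi^+_\eps(f).
\end{equation}

\emph{The limit $\eps\to0$.} For this $f$, Lemma~\ref{l.local}(3) bounds the integrand in \eqref{e.limit} by $C(1+|a|)^{-2}$ with $C$ independent of $\eps$. As $\eps\to0$ with $|s|\le\eps$, the Feynman--Kac weight for $\Pi^{\eps,s}_{q,a}$ tends to $1$ on paths with $\max\langle n_H,B_u\rangle<a$ and to $0$ on paths with $\max\langle n_H,B_u\rangle>a$. Hence, for all but countably many $a$, the measure $\Pi^{\eps,s}_{q,a}$ converges vaguely to the measure $\Pi_{q,a}$ with Laplace transform
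\[
p_t(e,e)\,\Prob_t\Big(\max_{u\le t}\langle n_H,B_u\rangle<a\Big).
\]
This transform vanishes for $a\le0$. For $a>0$ it is the Dirichlet heat kernel of $\{\langle n_H,x_1\rangle<a\}$ at $(e,e)$. Put $I_f(a)=(\Pi^0-\Pi_{q,a})(f)$. By dominated convergence,
\[
\lim_{\eps\to0}\Xi^\pm_\eps(f)=-\int_{\partial\Omega}\int_0^\infty I_f(a)\,da\,d\sigma .
\]

\emph{The constant.} For $f_*(\lambda)=e^{-\lambda}$ we have $\int_0^\infty I_{f_*}\,da=\Gamma(\frac{Q+1}2)\beta(n_H)$. By scaling, $I_{f(\cdot/t)}(a)=t^{Q/2}I_f(a\sqrt t)$, and likewise for $f_*$. Apply $\Pi^0-\Pi_{q,a}$ to the identity
\[
\int_0^\infty f(\lambda/t)f_*(t)\frac{dt}t=\int_0^\infty f_*(\lambda/t)f(t)\frac{dt}t
\]
and integrate over $a>0$. Fubini's theorem applies because both measures give $[0,E]$ mass at most $CE^{Q/2}$, and $I_f,I_{f_*}$ are integrable. We obtain
\[
\Gamma\Big(\frac{Q-1}2\Big)\int_0^\infty I_f\,da=\Gamma\Big(\frac{Q+1}2\Big)\beta(n_H)\int_0^\infty f(t)\,t^{\frac{Q-3}2}dt .
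\]
By \eqref{e.squeeze} and the normalization of $k$,
\[
A_-=A_+=-\B(\Omega)\int_0^\infty f\,d\big(t^{\frac{Q-1}2}\big)=-\B(\Omega)\int_0^1(1-t)^\gamma\,d\big(t^{\frac{Q-1}2}\big).
\]
With $\lambda=R^2$ this is the assertion.
\end{proof}

\section{Resolvent estimates: a commutator approach}\label{s.comm}

\subsection{Admissible groups}\label{s.key}
We work under the assumptions of Proposition~\ref{p.key}. We may assume that $\ell$ is large and, after a left translation, that $y=e$. We drop the index $y$. Since $\ell\le CR$, estimate \eqref{e.slow} holds with $\ell$ in place of $R$. Put
\[
c=\frac1{4r},\qquad\|f\|_\pm=\|(1+\ell W)^{\pm1/2}f\|,\qquad\Sz^2=\ell\big(1+\|W^{1/2}u\|^2\big).
\]
We will use two elementary inequalities,
\begin{equation}\label{e.basic}
\|Wf\|_-\le\ell^{-1}\|f\|_+,\qquad T^{-1}\|f\|^2\le|\langle f,(H-z)f\rangle|\le\|f\|_+\|(H-z)f\|_- .
\end{equation}
For a function $\chi$ on $V_r^*$, let $\chi(D)$ be the corresponding Fourier multiplier along the central subgroup $\exp V_r$, so that $Z\in V_r$ has symbol $i\tau(Z)$. It commutes with all left-invariant vector fields.

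\begin{lemma}\label{l.mult}
Let $\chi$ take values in a Hilbert space and satisfy $|\partial^\nu\chi|\le C_\nu h^{|\nu|}$ for all multi-indices $\nu$, where $1\le h\le\ell^{r-1-c/4}$. Then
\[
\|\chi(D)f\|_\pm\le C\|f\|_\pm,\qquad\|[U,\chi(D)]f\|_-\le Ch\ell^{-r}\|f\|_+ .
\]
If $f$ is a fixed Schwartz function, then $\chi(D)f$ has norm $O(\ell^{-\infty})$ outside the set
\[
\mathcal O=\{x\exp Z:\ d(e,x)\le\ell^{1/2},\ Z\in V_r,\ |Z|\le\ell^{r-1}\}.
\]
\end{lemma}

\begin{proof}
We work on one coset of $\exp V_r$ at a time. A smooth truncation of the kernel of $\chi(D)$ at distance $th$ convolves $\chi$ with a function of scale $(th)^{-1}$ having integral one and vanishing higher moments. By Taylor's formula this changes $\chi$ by $O(t^{-\infty})$. Hence $\|\one_S\chi(D)\one_{S'}\|=O(t^{-\infty})$ whenever $S$ and $S'$ are at distance at least $th$. This gives the last assertion.

Now cut the coset into cubes $Q_i$ of side $h$, indexed by a lattice. The pairs with $|i-j|>\ell^{c/4}$ contribute $O(\ell^{-\infty})$ to the operators in question, since $1\le1+\ell W\le1+\ell$. For the other pairs, \eqref{e.slow} shows that on $Q_i\cup Q_j$ the function $W$ is comparable to a constant $W_i$, and the oscillation of $U$ is at most $C(1+|i-j|)h\ell^{1-r}W_i$. Both bounds follow from Schur's test and $W_i/(1+\ell W_i)\le\ell^{-1}$.
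\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
Let $\eta=\ell^{-\alpha_1}$, where $\alpha\le\alpha_1\le c/4$. The exponents $\alpha_1$ and $\alpha_0$ are chosen at the end. In every factor $\eta^{-C}$ below, the exponent depends only on $\G$. By \eqref{e.unorm} we have $\|u\|^2\le C\ell^{1+3\alpha}$. Summing \eqref{e.subell} over unit balls gives
\begin{equation}\label{e.apriori}
\|Pu\|_+\le C\eta^{-C}\Sz
\end{equation}
for every fixed left-invariant operator $P$. Put $v=(H-\bar z)^{-1}\psi=\bar u$. We have to estimate $F'(z)=\langle v,u\rangle$.

\medskip\noindent\emph{Step 1. Decomposition in the central frequency.}
Let $\mathsf n$ be the largest rank of $J_\tau$, and let $\Delta(\tau)$ be the sum of the squares of the $\mathsf n\times\mathsf n$ minors of $J_\tau$ in orthonormal bases. This is a non-zero homogeneous polynomial. If $|\omega|=1$ and $\Delta(\omega)\ge\eta$, then $\omega$ is regular and the non-zero singular values of $J_\omega$ are at least $\eta^{1/2}/C$.

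Put $\kappa=\ell^{1-r+c/2}$, and let $\omega$ run over a maximal $\kappa$-separated subset of the unit sphere of $V_r^*$. Take a smooth partition $\sum q_\omega^2=1$ of the sphere, with $q_\omega$ supported within distance $2\kappa$ of $\omega$ and with derivatives of order $k$ bounded by $C_k\kappa^{-k}$. Let $0\le\chi_0\le1$ be supported in $[\eta,1/\eta]$, equal to $1$ on $[2\eta,1/(2\eta)]$, and satisfy $|(t\partial_t)^k\chi_0|\le C_k$. Define
\[
\chi_\omega(\tau)=\chi_0(|\tau|)\,q_\omega(\tau/|\tau|),\qquad f_\omega=\chi_\omega(D)f .
\]
From now on we keep only those $\omega$ with $\Delta(\omega)\ge\eta$. Let
\[
\Sigma_\eta=\{\tau:\ |\tau|\le\eta\ \text{ or }\ |\tau|\ge1/\eta\ \text{ or }\ \Delta(\tau/|\tau|)\le\eta\}.
\]
Choose $0\le\chi_*\le1$ equal to $1$ on $\Sigma_{2\eta}$ and supported in $\Sigma_{3\eta}$, to which Lemma~\ref{l.mult} applies with $h=\eta^{-2}$. Since $\kappa=o(\eta)$, we have $\sum\chi_\omega^2=1$ outside $\Sigma_{2\eta}$. Therefore
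\begin{equation}\label{e.split}
|\langle v,u\rangle|\le\|u\|\,\|\chi_*(D)u\|+\sum_\omega|\langle v_\omega,u_\omega\rangle| .
\end{equation}

\medskip\noindent\emph{Step 2. The exceptional frequencies.}
Let $\mathsf m$ be the joint spectral measure of $(L,D)$ in the vector $\psi$. Its marginal in $\tau$ has Fourier transform $Z\mapsto p_1(e,\exp Z)$, and so has a Schwartz density. The set where a non-zero polynomial is at most $\eta$ in absolute value has measure at most a constant times a positive power of $\eta$ in a fixed ball. Hence $\mathsf m(\R\times\Sigma_{C\eta})\le C'\eta^{c_1}$ for some $c_1=c_1(\G)>0$. By the scaling of $p_t$, the measure $e^\lambda\mathsf m$ is homogeneous of degree $Q$ under $(\lambda,\tau)\mapsto(t^2\lambda,t^r\tau)$. In the variables $(\lambda,\lambda^{-r/2}\tau)$ it is therefore a product measure with first factor $\lambda^{Q/2-1}d\lambda$. It follows that
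\[
\mathsf m(I\times\Sigma_{3\eta})\le C\eta^{c_1}|I|\qquad\text{for intervals }I\subset[1/4,4].
\]
Put $\varphi=\chi_*(D)^2\psi$, $T_0=\ell^{1-\alpha}$ and $z_0=E+i/T_0$. By the resolvent identity,
\[
\langle\varphi,u\rangle=\langle\varphi,(H-z_0)^{-1}\psi\rangle+(z-z_0)\langle(H-\bar z_0)^{-1}\varphi,u\rangle .
\]
By Lemmas~\ref{l.local}(1) and~\ref{l.mult} we may replace $H$ by $L$ in both resolvents, with error $O(\ell^{-\infty})$. The bounds on $\mathsf m$ then give
\[
|\langle\varphi,u\rangle|\le C\eta^{c_1}\log\ell+CT_0^{-1}(\eta^{c_1}T_0)^{1/2}\|u\|\le C\eta^{c_1/2}\ell^{2\alpha}.
\]
Since $(H-z)\chi_*(D)u=\chi_*(D)\psi+[U,\chi_*(D)]u$, we get from \eqref{e.basic} and Lemma~\ref{l.mult} that $T^{-1}\|\chi_*(D)u\|^2\le|\langle\varphi,u\rangle|+C\eta^{-C}\ell^{-r}\Sz^2$. Thus
\begin{equation}\label{e.bad}
\|u\|\,\|\chi_*(D)u\|\le C\big(\ell^{3\alpha}\eta^{c_1/4}+\eta^{-C}\ell^{-1/2}\big)\Sz^2 .
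\end{equation}

\medskip\noindent\emph{Step 3. A flow adapted to $\omega$.}
Fix $\omega$, and take $\theta$ from Definition~\ref{d.adm}, normalized to have norm one on $V_1$. Choose an orthonormal basis $X_j$ of $V_1$ with $\theta X_j=\theta_jX_j$ and $\theta_1=1$, such that $X_1,\dots,X_{\mathsf n}$ span $\K_\omega^\perp$. Let $Z\in V_r$ be the unit vector with $\omega(Z)=1$. For $i\le\mathsf n$ there is $Y_i\in V_{r-1}$ with $|Y_i|\le C\eta^{-1/2}$ such that for all $j$
\begin{equation}\label{e.dual}
[X_j,Y_i]=\one_{i=j}Z+Z_{ij},\qquad Z_{ij}\in\ker\omega .
\end{equation}

Let $\mathfrak k=\bigoplus\mathfrak k_k$ be the subalgebra generated by $\K_\omega$. We claim that $\mathfrak k_r=0$. For $Y\in\mathfrak k_{r-1}$ the map $\operatorname{ad}Y$ is a polynomial in elements of $\operatorname{ad}\K_\omega$, so $[Y,V_1]\subset[\K_\omega,V_{r-1}]\subset\ker\omega$. Thus $Y$ is in the right kernel of $J_\omega$. If $J_\tau(X,Y)\ne0$ for some $X\in\K_\omega$ and some $\tau$, then $J_{\omega+t\tau}$ has rank greater than $\mathsf n$ for small $t\ne0$, which is impossible. This proves the claim. (The rank argument is that of Duflo and Vergne \cite{DV}.)

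The derivation $\theta$ acts on $V_r/\ker\omega$ as a scalar $\vartheta\in[0,r]$. We lift $\theta$ to a linear map of $\mathfrak g$ by letting it act as $\vartheta$ on $V_r$. By our choice of inner product, this map is symmetric and has norm at most $r$. It vanishes on $\mathfrak k$, so it preserves $\mathfrak m=\mathfrak k^\perp\supset V_r$. Every $x\in\G$ is uniquely of the form $k\exp m$ with $k\in\exp\mathfrak k$ and $m=m_1+\dots+m_r\in\mathfrak m$. By the Baker--Campbell--Hausdorff formula this change of variables is triangular and polynomial, preserves Lebesgue measure and commutes with dilations. Its coefficients and those of its inverse are bounded uniformly in $\omega$. Define
\[
\Phi_t(k\exp m)=k\exp(e^{t\theta}m),\qquad e^{itA}f=e^{t\operatorname{tr}\theta/2}f\circ\Phi_t .
\]
Then $e^{itA}$ is a unitary group, and $\Phi_t(x\exp Z')=\Phi_t(x)\exp(e^{t\vartheta}Z')$ for $Z'\in V_r$.

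The function $m$, the flow $\Phi_t$ and the left-invariant vector fields are all invariant under left translation by $\exp\mathfrak k$, and they are homogeneous under dilations. Modulo $\exp\ker\omega$, the map $\Phi_t$ is the automorphism with differential $e^{t\theta}$. We deduce the following, where $m_k$ has degree $k$ and all polynomials are homogeneous, with coefficients bounded uniformly in $\omega$.
\begin{itemize}
\item[(a)] If $P$ is a left-invariant operator homogeneous of degree $j$, then $Pm_k$ is a polynomial in $m$ of degree $k-j$.
\item[(b)] In the left-invariant frame, the $V_k$ component of the generator of $\Phi_t$ is a polynomial in $m$ of degree $k$.
\item[(c)] For a unit vector $Y\in V_j$ and $|t|\le1$ we have $Ye^{itA}=e^{itA}(e^{t\theta}Y+tE_{Y,t})$. Here $E_{Y,t}$ is a vector field with values in $\ker\omega$, which is a polynomial in $m$ of degree $r-j$ and vanishes if $j=r$.
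\end{itemize}

\medskip\noindent\emph{Step 4. Localization near $\exp\mathfrak k$.}
We write $\Sz_\omega$ for non-negative numbers, which may increase from line to line, such that
\[
\sum_\omega\Sz_\omega^2\le C\eta^{-C}\Sz^2 .
\]
In particular they absorb factors $C\eta^{-C}$ and $(T/\ell)^{\pm1}$. They also absorb errors $O(\ell^{-\infty})$, since the number of $\omega$ is polynomial in $\ell$.

Put $\chi'_\omega=\chi_\omega/(i\tau(Z))$ and $u_\omega'=\chi_\omega'(D)u$, so that $Zu'_\omega=u_\omega$. Lemma~\ref{l.mult} applies to the vector-valued symbols $(\chi_\omega)_\omega$ and $(\eta\chi'_\omega)_\omega$ with $h=(\kappa\eta)^{-1}$. On $\supp\chi_\omega$ we have $|\tau(Z')|\le2\kappa/\eta$ for unit vectors $Z'\in\ker\omega$. So \eqref{e.apriori} gives, for left-invariant $P$ of bounded order with coefficients $O(\eta^{-C})$,
\begin{equation}\label{e.pieces}
\|Pu_\omega\|_+\le\Sz_\omega,\qquad\|Z'Pu_\omega\|\le\kappa\Sz_\omega,\qquad\|[U,\chi_\omega(D)]Pu\|_-\le\ell^{-1-c/2}\Sz_\omega ,
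\end{equation}
and the same bounds hold for $u'_\omega$ and $\chi'_\omega$. Moreover,
\begin{equation}\label{e.Apsi}
\|A\psi_\omega\|\le\ell^{-1/2}\Sz_\omega .
\end{equation}
Indeed, $A\psi$ is a combination, with bounded coefficients, of finitely many fixed Schwartz functions. The commutator $[A,\chi_\omega(D)]$ is a bounded multiple of $(\tau\cdot\partial_\tau\chi_\omega)(D)$, and $\sum_\omega|\tau\cdot\partial_\tau\chi_\omega|^2\le C$. Hence $\sum_\omega\|A\psi_\omega\|^2\le C$.

Put $b_k=\ell^{\,k-(r+1-k)c}$, so that $b_1=\ell^{3/4}$ and $b_r=\ell^{r-c}$. Let $\zeta=\prod_k\zeta_0(|m_k|^2/b_k^2)$, where $\zeta_0\in C_c^\infty(\R)$ equals $1$ near $0$. Then $\zeta=1$ in a neighborhood of $\mathcal O$. On $\supp\zeta$,
\begin{equation}\label{e.monomial}
\text{a monomial of degree $j\ge1$ in $m_1,\dots,m_k$ is }O\big(\ell^{\,j-(r+1-k)c}\big).
\end{equation}
By (a) it follows that $|X_jm_k|\le Cb_k\ell^{-1-c}$ for $k\ge2$, and that $|Pm_k|\le Cb_k\ell^{-3j/4}$ for all $k$ if $P$ has degree $j\ge1$. For $i\le\mathsf n$, let $\zeta_i$ be the partial derivative of $\zeta$ with respect to $m_1$ in the direction $X_i$, and let $\zeta_i=0$ for $i>\mathsf n$. Then
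\begin{equation}\label{e.zeta}
|X_i\zeta-\zeta_i|\le C\ell^{-1-c},\qquad|\zeta_i|\le C\ell^{-3/4},\qquad|L\zeta|+|\nabla\zeta_i|+|L\zeta_i|\le C\ell^{-3/2}.
\end{equation}
The derivatives of $\zeta$ and $\zeta_i$ along $V_r$ are $O(1/b_r)=O(\kappa)$. Define
\[
w=\zeta u_\omega-\sum_{i\le\mathsf n}\zeta_iY_iu'_\omega .
\]
By \eqref{e.pieces} we have $\|Pw\|_+\le\Sz_\omega$ and $\|Z'w\|\le\kappa\Sz_\omega$.

The second term in $w$ is chosen to cancel the main part of $[L,\zeta]u_\omega$. By \eqref{e.dual} we have $[L,Y_i]=-2X_iZ-2\sum_jX_jZ_{ij}$, and therefore
\begin{align*}
(H-z)(\zeta u_\omega)&=\zeta\psi_\omega+\zeta[U,\chi_\omega(D)]u-2\sum_j(X_j\zeta)X_ju_\omega+(L\zeta)u_\omega,\\
(H-z)(\zeta_iY_iu'_\omega)&=-2\zeta_iX_iu_\omega-2\zeta_i\sum_jX_jZ_{ij}u'_\omega+[L,\zeta_i]Y_iu'_\omega+\zeta_i\chi'_\omega(D)Y_i\psi\\
&\quad+\zeta_i[U,\chi'_\omega(D)]Y_iu-\zeta_i\chi_\omega'(D)\big((Y_iU)u\big).
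\end{align*}
The terms $(1-\zeta)\psi_\omega$ and $\zeta_i\chi'_\omega(D)Y_i\psi$ are $O(\ell^{-\infty})$ by Lemma~\ref{l.mult}. The last term is at most $\ell^{-7/4}\Sz_\omega$ in $\|\cdot\|_-$, by the same lemma, \eqref{e.slow} and \eqref{e.basic}. The remaining terms are estimated by \eqref{e.pieces} and \eqref{e.zeta}. We conclude that
\begin{equation}\label{e.w}
(H-z)w=\psi_\omega+f,\qquad\|f\|_-\le\ell^{-1-c/2}\Sz_\omega .
\end{equation}
The function $u_\omega$ satisfies an equation of the same form. Applying \eqref{e.basic} to the difference gives
\begin{equation}\label{e.close}
\|w-u_\omega\|\le\ell^{-c/4}\Sz_\omega .
\end{equation}

\medskip\noindent\emph{Step 5. The commutator identity.}
Let $|t|\le\ell^{c-1}$. By (b), \eqref{e.monomial} and \eqref{e.slow}, the derivatives of $U$ and $W$ along the flow lines issuing from $\supp\zeta$ are at most $C\ell^{1-c}W$. So on $\supp\zeta$ the function $W\circ\Phi_t$ is comparable to $W$, and $|U\circ\Phi_t-U|\le C|t|\ell^{1-c}W$. Hence
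\begin{equation}\label{e.pot}
\|e^{itA}w\|_+\le\Sz_\omega,\qquad|\langle w,[U,e^{itA}]w\rangle|\le|t|\ell^{-c}\Sz_\omega^2 .
\end{equation}
By (c) and \eqref{e.monomial},
\begin{equation}\label{e.kin}
\|E_{Y,t}w\|\le\ell^{r-1-c}\kappa\,\Sz_\omega=\ell^{-c/2}\Sz_\omega .
\end{equation}
Define positive measures $\nu_0,\nu_1$ on $\R$ through their transforms $\hat\nu(t)=\int e^{it\xi}\nu(d\xi)$ by
\[
\hat\nu_0(t)=\langle w,e^{itA}w\rangle,\qquad\hat\nu_1(t)=\sum_j\theta_j\langle X_jw,e^{itA}X_jw\rangle .
\]
We compute $\mathcal C(t)=\langle Hw,e^{itA}w\rangle-\langle e^{-itA}w,Hw\rangle$ in two ways. By (c), \eqref{e.pot} and \eqref{e.kin},
\[
\mathcal C(t)=\sum_j2\sinh(t\theta_j)\langle X_jw,e^{itA}X_jw\rangle+O(|t|\ell^{-c/2}\Sz_\omega^2)=2t\hat\nu_1(t)+O(|t|\ell^{-c/2}\Sz_\omega^2).
\]
On the other hand, insert $Hw=zw+\psi_\omega+f$ and subtract $\mathcal C(0)=0$. By \eqref{e.Apsi}, \eqref{e.w} and \eqref{e.pot},
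\[
\mathcal C(t)=-\frac{2i}T\big(\hat\nu_0(t)-\hat\nu_0(0)\big)+O\big((|t|\ell^{-1/2}+\ell^{-1-c/2})\Sz_\omega^2\big).
\]
Consequently
\begin{equation}\label{e.transport}
\Big|\hat\nu_1(t)-\frac{\hat\nu_0(t)-\hat\nu_0(0)}{iTt}\Big|\le\min\Big\{\ell^{-c/2}\Big(1+\frac1{\ell|t|}\Big),\ \ell^r\Big\}\Sz_\omega^2 ,
\end{equation}
where the second bound comes from $\|Aw\|\le\ell^r\Sz_\omega$.

Fix a real even Schwartz function $\Theta$ with Fourier support in $[-1/2,1/2]$ and with $\Theta\ge1$ on $[-1,1]$. Let $k(\xi)=\Theta((\xi-\xi_0)/a)^2$, where $\ell^{1-c}\le a\le\ell^{1-c/8}$. Then $k(\xi)=\int\tilde k(t)e^{it\xi}dt$ with $|\tilde k|\le Ca\one_{|t|\le1/a}$. Integrating the difference in \eqref{e.transport} against $\tilde k$, and using $(a/\ell)\log\ell\le C$, we get
\begin{equation}\label{e.test}
\int k\,d\nu_1=\frac1T\int\Big(\int_0^\xi k\Big)\nu_0(d\xi)+O(\ell^{-c/2}\Sz_\omega^2).
\end{equation}

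\medskip\noindent\emph{Step 6. Separation of $u_\omega$ and $v_\omega$.}
Put $a_0=\ell^{1-c/4}$ and $a_1=\ell^{1-c/8}$. First take $a=a_0$ and $\xi_0=-a_1$ in \eqref{e.test}. The primitive $\int_0^\xi k$ is $O(\ell^{-\infty})$ for $\xi\ge0$, is non-positive for $\xi\le0$, and is at most $-a_0/C$ for $\xi\le-a_1$. Since the left side of \eqref{e.test} is non-negative,
\begin{equation}\label{e.left}
\|\one_{(-\infty,-a_1]}(A)w\|^2\le\ell^{-c/4}\Sz_\omega^2 .
\end{equation}

Next take $a=a_1$ and $\xi_0=0$, and put $G=\Theta(A/a_1)$. Now the primitive is $O(a_1)$, so $\|GX_1w\|^2\le\ell^{-c/8}\Sz_\omega^2$. The operator $G$ is an integral of $e^{itA}$ over $|t|\le1/a_1$ against a measure of bounded total variation. Hence (c) and \eqref{e.kin} give $\|X_1Gw\|\le\ell^{-c/16}\Sz_\omega$ and $\|Y_1Gw\|\le\Sz_\omega$. With $Z_1=[X_1,Y_1]\in V_r$, it follows that
\[
|\langle Gw,Z_1Gw\rangle|\le2\|X_1Gw\|\,\|Y_1Gw\|\le\ell^{-c/16}\Sz_\omega^2 .
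\]
By \eqref{e.close} and $\|Z_1Gw\|+\|Z_1Gu_\omega\|\le\Sz_\omega$, the same bound holds for $|\langle Gu_\omega,Z_1Gu_\omega\rangle|$. The central frequencies of $Gu_\omega$ lie in dilates of $\supp\chi_\omega$ by factors close to $1$. There $\tau(Z_1)\ge|\tau|(1-C\kappa\eta^{-1/2})\ge\eta/4$, and therefore $\|Gu_\omega\|^2\le\ell^{-c/16}\Sz_\omega^2$. Combining this with \eqref{e.left} and \eqref{e.close}, we arrive at
\[
\|\one_{(-\infty,0]}(A)u_\omega\|\le\ell^{-c/32}\Sz_\omega .
\]

Steps 4--6 apply equally to $v$, with the same operator $A$. The only change is the sign of $1/T$ in \eqref{e.test}. Taking $\xi_0=a_1$ in place of $-a_1$, we get $\|\one_{[0,\infty)}(A)v_\omega\|\le\ell^{-c/32}\Sz_\omega$. Hence $|\langle v_\omega,u_\omega\rangle|\le\ell^{-c/32}\Sz_\omega^2$. By \eqref{e.split} and \eqref{e.bad},
\[
|F'(z)|\le C\big(\ell^{3\alpha}\eta^{c_1/4}+\eta^{-C}\ell^{-c/32}\big)\Sz^2 .
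\]
Choose $\alpha_1$ so that $\eta^{-C}\le\ell^{c/64}$, and then $\alpha_0=\min(\alpha_1,c_1\alpha_1/24)$. The proposition follows with $c_0=\min(c/64,c_1\alpha_1/8)$.
\end{proof}

\subsection{Arbitrary groups and $C^2$ boundaries}
Here we commute with the full dilation, corrected by a translation so that it almost preserves the boundary.

\begin{proof}[Proof of Theorem~\ref{t.main}, part (3)]
A remainder $o(\lambda^{(Q-1)/2})$ would contradict part (2), since $\B(\Omega)>0$. It remains to prove the upper bound.

Lemmas~\ref{l.sandwich}, \ref{l.local} and \ref{l.average} use only that $\phi$ is $1$-Lipschitz for $d_0$ and comparable to the signed distance. We now take such a $\phi$ of class $C^2$ with bounded left-invariant second derivatives. It is obtained by gluing a defining function to a mollified distance function and multiplying by a small constant. Fix $\eps=1/4$, and define
\begin{gather*}
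\mathcal F(\zeta)=\int_{\Omega_R}(F_y-F^0)(\zeta)\,dy,\qquad\mathcal R_s(E)=N(E,H_s)-c_\G|\Omega_R|E^{Q/2},\\
\mathcal E(a)=1+\frac1M\sup_{|E-1|\le a}\int_{-a}^a|\mathcal R_s(E)|\,ds,\qquad\tfrac14\le a\le\tfrac12 .
\end{gather*}
By Lemma~\ref{l.sandwich} it suffices to show that $\mathcal E(1/4)\le C$.

By Lemma~\ref{l.local} and \eqref{e.vol} we have $N(E,H_s)=\int_{\Omega_R}\int_{\lambda<E}e^\lambda d\mu_y\,dy+O(M)$. In particular $\mathcal E(a)\le CR$. For the same reason $\mathcal F=O(M)$ on the path $\Gamma_1$. Apply Lemma~\ref{l.pleijel} with $\gamma=0$ to $\int_{\Omega_R}\mu_y\,dy$ and to $|\Omega_R|e^{-\lambda}\Pi^0$, and use $|\mathcal F(E+it)|\le CM+\int_t^1|\mathcal F'(E+it')|\,dt'$. This gives
\begin{equation}\label{e.R}
|\mathcal R_s(E)|\le CM\Big(1+\frac RT\Big)+C\int_{1/T}^1t\,|\mathcal F'(E+it)|\,dt .
\end{equation}

\medskip\noindent\emph{Step 1. A bound for $\mathcal F'$.}
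Let $D_y$ be the generator of the dilations $x\mapsto y\delta_{e^t}(y^{-1}x)$. Then $D_y+Q/2$ is antisymmetric and $[H,D_y]=2L-D_yU$. Computing $\int u_y[H,D_y]u_y$ by means of $(H-z)u_y=\psi_y$, we find
\begin{equation}\label{e.virial}
2zF_y'=-2\int u_y\Big(D_y+\frac Q2+1\Big)\psi_y+\int(2U+D_yU)u_y^2 .
\end{equation}
Let $\mathcal V_1$ be a compactly supported $C^1$ vector field with $\mathcal V_1\phi=1$ on $\partial\Omega$, and put $\mathcal V=R^{-1}(\delta_R)_*\mathcal V_1$. The field $\rho\mathcal V$ vanishes on $\partial\Omega_R$ and has bounded divergence. Let $\mathcal V^y$ be the right-invariant field which agrees with $\mathcal V$ at $y$. A left translation of $y$ has the same effect on $F_y$ as composing $U$ with that translation. So the derivative of $y\mapsto F_y$ along $\mathcal V$ is $-\int(\mathcal V^yU)u_y^2$. Subtracting from \eqref{e.virial} the same identity for $L$, we get
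\begin{equation}\label{e.virial2}
\big(2z\partial_z-\rho(y)\mathcal V\big)(F_y-F^0)=O(\|u_y-u_y^0\|)+\int\big(2U+(D_y+\rho(y)\mathcal V^y)U\big)u_y^2 .
\end{equation}

Let $y\in\Omega_R$ and write $d=d(x,y)$. Suppose first that $|\rho(x)|\le R$, so that $\delta_{1/R}x$ stays in a bounded set. The functions $R^{-1}\tilde\rho\circ\delta_R$ are locally bounded in $C^2$, and they differ from $\phi$ by $O(1/R)$ locally in $C^1$. Taylor's formula in exponential coordinates centered at $\delta_{1/R}y$ gives
\[
D_y\tilde\rho(x)=\tilde\rho(x)-\tilde\rho(y)+O\Big(\frac{d^2}R\Big),\qquad\mathcal V^y\tilde\rho(x)=1+O\Big(\frac{1+d+\rho(y)}R\Big).
\]
Since $\rho(y)\le|\rho(x)|+d$, it follows that
\[
|(D_y+\rho(y)\mathcal V^y)\tilde\rho(x)|\le C(1+|\rho(x)|)^C+Cd^2/R .
\]
This also holds for $|\rho(x)|\ge R$, because then $d\le C|\rho(x)|$ and the vector fields have polynomial coefficients. So the coefficient of $u_y^2$ in \eqref{e.virial2} is at most $C(\one_{\rho<-3}+W^{1/2}+Wd^2/R)$ in absolute value.

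On $\{\rho\le-2\}$ we have $U-E\ge3$. Pair the equation for $u_y$ with $\chi(\rho)^2u_y$, where $\chi=1$ on $(-\infty,-3]$ and $\chi=0$ on $[-2,\infty)$. The real part gives
\[
\|\one_{\rho<-3}u_y\|^2\le C\|\one_{\rho<-2}\psi_y\|^2+C\|W^{1/2}u_y\|^2 ,
\]
and the first term on the right has integral $O(M)$ over $y\in\Omega_R$.

To estimate $u_y-u_y^0$, take $\alpha=1/9$ and $\ell=\rho(y)/2$. Use Lemma~\ref{l.local}(1) if $\ell\ge T^{9/8}$, estimate \eqref{e.unorm} and $\|u^0_y\|\le CT^{1/2}$ if $\ell\le T^{9/8}$, and the trivial bound $CT$ if $\ell\le2$. By \eqref{e.vol},
\[
\int_{\Omega_R}\|u_y-u_y^0\|\,dy\le CMT^{13/8}.
\]

Now integrate \eqref{e.virial2} over $y\in\Omega_R$. Integrate the term containing $\rho\mathcal V$ by parts, and use $|F_y-F^0|\le C\|u_y-u_y^0\|$. Apply \eqref{e.dwell2} with $\varsigma=1/2$ to the terms with weight $W^{1/2}$ or $W$, and \eqref{e.dwell1} to the term with weight $Wd^2/R$. The result is
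\begin{equation}\label{e.Fprime}
\int_{-a}^a|\mathcal F'(z)|\,ds\le CMT^{13/8}+\frac{CT^2}R\Big(M+\int_{-a}^a\Tr W|H_s-z|^{-2}\one_{[-1,3]}(H_s)\,ds\Big).
\end{equation}

\medskip\noindent\emph{Step 2. Iteration.}
Lemma~\ref{l.average} would lose a logarithm in the last term, so we estimate it in terms of $\mathcal E$. Let $1/4\le a<a'\le1/2$, and let $I\subset[1-a',1+a']$ be an interval. First order perturbation theory gives, for almost every $s$,
\[
\Tr W\one_I(H_s)=-\frac d{ds}\int_I\mathcal R_s(E)\,dE .
\]
Integrating against a piecewise linear cutoff in $s$ we get
\[
\int_{-a}^a\Tr W\one_I(H_s)\,ds\le(a'-a)^{-1}M|I|\,\mathcal E(a').
\]
Also $\Tr W\one_{[-1,3]}(H_s)\le CM$. Hence, for $|E-1|\le a$, the parenthesis in \eqref{e.Fprime} is at most $C(a'-a)^{-2}MT\mathcal E(a')$. Inserting this in \eqref{e.R} yields
\[
\mathcal E(a)\le C\Big(1+\frac RT+\frac TR\,\frac{\mathcal E(a')}{(a'-a)^2}\Big).
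\]
This holds for $T\ge1$, and also for $0<T<1$ because $\mathcal E\le CR$. Optimizing in $T$ we obtain
\[
\mathcal E(a)\le C(a'-a)^{-1}\mathcal E(a')^{1/2}.
\]
Iterate along $a_j=1/2-2^{-j-2}$. Since $\mathcal E(1/2)<\infty$, we get $\mathcal E(1/4)\le\prod_{j\ge0}(C2^{j+3})^{2^{-j}}$, a finite bound independent of $R$.
\end{proof}

\section{Applications}\label{s.appl}

\subsection{P\'olya's inequality and multiplicities}
The analogue of P\'olya's conjecture on $\G$ is the inequality $\lambda_n\ge\bar\lambda_n$. On admissible groups it can fail for at most finitely many $n$.

\begin{corollary}
Let $\Omega$ be a bounded Lipschitz domain in an admissible group. Then $\lambda_n>\bar\lambda_n$ for all large $n$. Moreover $\lambda_{n+1}-\lambda_n=o(\lambda_n^{1/2})$, and the multiplicity of $\lambda_n$ is $o(\lambda_n^{(Q-1)/2})$.
\end{corollary}

\begin{proof}
The first two claims follow from Corollary~\ref{c.eig} and $\B(\Omega)>0$. The multiplicity is at most $N(\lambda_n+1,L_\Omega)-N(\lambda_n,L_\Omega)$, to which Theorem~\ref{t.main}(1) applies.
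\end{proof}

\subsection{Small time behavior of the Hilbert--Schmidt norm}
Let $P_t^\Omega=e^{t\mathcal L_\Omega}$. The proof of the main theorem in \cite{CG} rests on the bound $\|P_t^\Omega\|^2_{\mathrm{HS}}\le C|\Omega|^2t^{-Q}$. For Lipschitz domains the precise behavior is as follows.

\begin{corollary}\label{c.HS}
Let $\Omega$ be a bounded Lipschitz domain in any Carnot group of step $r\ge2$. Then, as $t\to0$,
\[
\|P^\Omega_{t/2}\|_{\mathrm{HS}}^2=p_1(e,e)\Big(|\Omega|\,t^{-\frac Q2}-t^{-\frac{Q-1}2}\int_{\partial\Omega}\E_1\max_{u\le1}\langle n_H,B_u\rangle\,d\sigma\Big)+o\big(t^{-\frac{Q-1}2}\big).
\]
\end{corollary}

\begin{proof}
The left side equals $\sum_n e^{-t\lambda_n}=t^2\int_0^\infty e^{-t\lambda}\sum_n(\lambda-\lambda_n)_+\,d\lambda$. Insert Theorem~\ref{t.main}(2) with $\gamma=1$.
\end{proof}

\begin{example}
On a Heisenberg group with its standard inner product, and on a free Carnot group, the isometric automorphisms act transitively on the unit sphere of $V_1$. Then $\beta(\xi)$ is a positive multiple of $|\xi|$. By Corollary~\ref{c.HS}, the Dirichlet spectrum of a bounded Lipschitz domain determines its volume and its horizontal perimeter. This covers the Kor\'anyi ball, whose boundary has two characteristic points.
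\end{example}

\end{document}
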